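\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newcommand{\BZ}{\mathbb Z}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BR}{\mathbb R}
\newcommand{\BP}{\mathbb P}
\newcommand{\CA}{\mathcal A}
\newcommand{\CG}{\mathcal G}
\newcommand{\CI}{\mathcal I}
\newcommand{\CL}{\mathcal L}
\newcommand{\CO}{\mathcal O}
\newcommand{\CP}{\mathcal P}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ff}{\mathfrak f}
\newcommand{\bv}{\mathbf v}
\newcommand{\pf}{\mathrm{pf}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\Adm}{Adm}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Res}{Res}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{axiom}[theorem]{Axiom}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
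\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\begin{document}

\title[Affineness of EKOR strata]{Hasse invariants and affineness of strata in Shimura varieties with parahoric level}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the affineness of the \emph{Ekedahl-Kottwitz-Oort-Rapoport strata} (EKOR strata) in the special fiber of a Shimura variety with parahoric level at $p$. These strata were defined by He and Rapoport \cite{HR}. They are the Ekedahl-Oort strata when the level is hyperspecial, and the Kottwitz-Rapoport strata (KR strata) when the level is Iwahori. A \emph{Hasse invariant} of a stratum is a section of a line bundle on its closure whose non-vanishing locus is the stratum. If the closure is proper and the line bundle is ample, then a stratum with a Hasse invariant is affine.

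At hyperspecial level the situation is well understood. Oort \cite{Oo} proved that the strata in the Siegel case are quasi-affine. Hasse invariants for all strata were constructed by Boxer \cite{Bo} for PEL types A and C, and by Goldring/Koskivirta \cite{GK} for Hodge type. In particular, all Ekedahl-Oort strata of a compact Shimura variety of Hodge type are affine. Both works use the Hasse invariants to attach Galois representations to torsion classes in coherent cohomology. For smooth splitting models, comp.\ Shen/Zheng \cite{SZ}.

Less is known at general parahoric level. Whether the strata are (quasi-)affine is among the questions left aside in the introduction of \cite{HR}. G\"ortz/Yu \cite{GY} proved that the KR strata of the Siegel variety with Iwahori level are quasi-affine. Shen/Yu/Zhang \cite[Theorem C]{SYZ} extended this to the Kisin-Pappas models, and deduced quasi-affineness of EKOR strata from one of the axioms of \cite{HR}. To our knowledge, the existence of Hasse invariants and the affineness of the strata have remained open, even for compact Shimura varieties.

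\smallskip

We show here that the answer depends on $p$, and we find the threshold. It involves two integers $h_K$ and $c_\mu$, attached to the parahoric subgroup $K$ and to the Hodge cocharacter $\mu$. If the group at $p$ is a general linear or a symplectic similitude group, then $h_K$ is the number of homothety classes in the lattice chain which defines $K$. If the group splits over an unramified extension, then $c_\mu\le 1$. Our first result (Theorem \ref{thm Hasse} and Corollary \ref{cor affine}) concerns Shimura varieties of Hodge type with arbitrary parahoric level and arbitrary ramification. \emph{If
\begin{equation}\label{bound}
p>c_\mu h_K,
\end{equation}
then every EKOR stratum has a Hasse invariant, and every EKOR stratum with proper closure is affine.} At hyperspecial level, \eqref{bound} holds for all $p$.

Our second result (Theorem \ref{thm nonaffine}) says that this bound cannot be improved. \emph{For every prime $p$ and every integer $m\ge p$, there is a compact unitary Shimura variety with $c_\mu=1$ and $h_K=m$ which has a non-affine EKOR stratum.} Thus affineness can fail for every prime, and for $p=2$ it can fail for a chain of only two lattices.

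Let us state the limits of these results. The bound is optimal as a bound in terms of $h_K$ when $c_\mu=1$; an individual Shimura variety may well have affine strata for smaller $p$. Also, we do not discuss the extension of the Hasse invariants to the minimal compactification.

The proof of the first result follows the pattern of the affineness criterion of Deligne/Lusztig \cite[\S 9]{DL} and of the construction in \cite{GK}: one writes down a section on the stratum, and computes its orders along the boundary by Chevalley's formula. Here this is done in the affine flag variety. The orders are governed by the orbit of a point of the apartment under $w\sigma$, and the decomposition into stable pieces of Lusztig and He, in the form given in \cite{HR}, allows us to descend from Iwahori level. For the second result we produce a valuation, centered on the boundary of a stratum, along which no regular function has a pole. It lies in a one-parameter family of monomial valuations, on which the order of any function is concave and has a scaling symmetry. This is similar in spirit to the Koecher principle at a Hilbert modular cusp.

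The paper is organized as follows. Section \ref{s:rec} contains the group-theoretic notation. In section \ref{s:axioms}, we isolate the two properties of integral models that we use. In section \ref{s:Hasse}, we construct the Hasse invariants. In section \ref{s:val}, we prove an inequality for monomial valuations, which is applied in section \ref{s:non} to produce non-affine strata. Section \ref{s:Siegel} spells out the first result for Siegel modular varieties.

\section{Recollections on alcoves and on stable pieces}\label{s:rec}

In this section, we define the integers $h_K$ and $c_\mu$, and recall the decomposition which underlies the EKOR stratification.

Let $k=\overline{\mathbb F}_p$ and $\breve\BQ_p=W(k)[1/p]$, with Frobenius $\sigma$. Let $G$ be a connected reductive group over $\BQ_p$. We choose a maximal $\breve\BQ_p$-split torus $S$ which is defined over $\BQ_p$ and contains a maximal $\BQ_p$-split torus. Let $T$ be its centralizer, $W_0$ the relative Weyl group over $\breve\BQ_p$, and $\tilde W$ the Iwahori Weyl group. Let $\CA$ be the extended apartment of $S$, an affine space under $X_*(S)_\BR$ on which $\tilde W$ and $\sigma$ act. An element $t\in T(\breve\BQ_p)$ acts as the translation by the vector $\xi_t$ such that $\langle\chi,\xi_t\rangle=-\val\chi(t)$ for all $\breve\BQ_p$-rational characters $\chi$ of $T$.

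There is a reduced root system $\Sigma$ such that, with a special point as origin, the walls in $\CA$ are the zero sets of the functions $a+n$, for $a\in\Sigma$ and $n\in\BZ$. We call these functions the \emph{affine roots}. Fix a $\sigma$-stable alcove $\fa$ and a $\sigma$-stable facet $\ff$ in its closure. They define parahoric subgroups $I\subset K$, with group schemes $\CI$ and $\CG$ over $\BZ_p$. We put $\breve I=\CI(W(k))$ and $\breve K=\CG(W(k))$. Let $\breve K_1$ be the pro-unipotent radical of $\breve K$, and let $\overline K=\breve K/\breve K_1$, a connected reductive group with Weyl group $W_K$. Let ${}^K\tilde W$ be the set of $w\in\tilde W$ of minimal length in $W_Kw$. Thus $w\in{}^K\tilde W$ if and only if each affine root which vanishes on $\ff$ has the same sign on $\fa$ and on $w\fa$.

For each irreducible component of $\Sigma$, the simple affine roots $\alpha_i$ of that component satisfy a relation $\sum m_i\alpha_i=1$ with positive integers $m_i$. Let $h$ be the sum of the $m_i$ over those $\alpha_i$ which do not vanish on $\ff$. We define $h_K$ as the maximum of the numbers $h$ over all components. We fix a point $x_\ff\in\ff$ at which every simple affine root not vanishing on $\ff$ takes the value $1/h$, with $h$ belonging to its component. Then $\sigma(x_\ff)-x_\ff$ is killed by all roots, and for every affine root $\beta$,
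\begin{equation}\label{gap}
\beta|_\ff=0\quad\text{or}\quad |\beta(x_\ff)|\ge 1/h_K .
\end{equation}

Let $\{\mu\}$ be a conjugacy class of cocharacters of $G$, and let $\underline\mu$ be the image of a dominant representative in the inertia coinvariants of $X_*(T)$. The admissible set $\Adm(\{\mu\})$ consists of the $w\in\tilde W$ with $w\le t^{\mu'}$ for some $\mu'\in W_0\underline\mu$. We put
\[
{}^K\!\Adm(\{\mu\})=\Adm(\{\mu\})\cap{}^K\tilde W,\qquad c_\mu=\max_{a\in\Sigma}|\langle a,\underline\mu\rangle|\in\BZ .
\]
The following is a weak form of the fact that admissible elements are permissible \cite{KR}.

\begin{lemma}\label{perm}
Let $w\in\Adm(\{\mu\})$ and let $x$ lie in the closure of $\fa$. Then $|\langle a,wx-x\rangle|\le c_\mu$ for all $a\in\Sigma$.
\end{lemma}

\begin{proof}
These inequalities define a convex $W_0$-stable set of vectors, which contains $wx-x$ for $w=t^{\mu'}$. If $s_\beta w<w$ for an affine root $\beta$, we may assume $\beta(x)\ge0\ge\beta(wx)$. Then $s_\beta wx-x=(wx-x)-\beta(wx)\beta^\vee$ lies on the segment between $wx-x$ and its reflection $(wx-x)-(\beta(wx)-\beta(x))\beta^\vee$. We conclude by descending induction on the length.
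\end{proof}

For $X\subset G(\breve\BQ_p)$, we write $\breve K_\sigma(X)=\{hg\sigma(h)^{-1}\mid h\in\breve K,\ g\in X\}$. For $w\in{}^K\tilde W$, put $G_w=\breve K_\sigma(\breve Iw\breve I)$. The next result goes back to Lusztig and He.

\begin{theorem}\label{pieces}
{\rm a) (cf.\ \cite[Theorem 6.1]{HR})} The group $G(\breve\BQ_p)$ is the disjoint union of the sets $G_w$, for $w\in{}^K\tilde W$. Furthermore, $G_w=\breve K_\sigma(\breve K_1w\breve K_1)$.

\smallskip
{\rm b) (cf.\ \cite[Proposition 6.6]{HR} and the recursion following its proof)} For any $v\in\tilde W$, the set $\breve Iv\breve I$ meets $G_w$ only if $\ell(w)\le\ell(v)$.

\smallskip
{\rm c) (cf.\ \cite[Theorem 6.10]{HR})} The set $\breve K\Adm(\{\mu\})\breve K$ is the union of the $G_w$ with $w\in{}^K\!\Adm(\{\mu\})$. \qed
\end{theorem}

\section{Axioms on the special fiber}\label{s:axioms}

Let $Sh_K$ be the reduced geometric special fiber of an integral model of a Shimura variety whose group at $p$ is $G$, whose level at $p$ is $K$, and whose level away from $p$ is sufficiently small. We write $X^\pf$ for the perfection of a $k$-scheme $X$, and $LG$, $L^+\CG$ for the Witt vector loop groups, cf.\ \cite{Zh,BS}. For a variety $X$, every line bundle on $X^\pf$, and every section of it, has a $p$-power which is defined on $X$.

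\begin{axiom}[Existence of a shtuka]\label{ax shtuka}
There are a left $L^+\CG$-torsor $\CP$ over $Sh_K^\pf$ and a morphism $\varphi\colon\CP\to LG$ such that $\varphi(hz)=h\varphi(z)\sigma(h)^{-1}$, and such that $\varphi(\CP(k))\subset\breve K\Adm(\{\mu\})\breve K$.
\end{axiom}

The conventions in the literature differ in replacing $\{\mu\}$ by its inverse or by a Frobenius twist. This does not change $c_\mu$.

\begin{definition}[\cite{HR}]
For $w\in{}^K\!\Adm(\{\mu\})$, the stratum $EKOR_{K,w}$ is the set of points of $Sh_K$ over which $\varphi$ takes values in $G_w$. For $K=I$, we also write $KR_{I,w}$.
\end{definition}

Let $V$ be a faithful representation of $G$ over $\BQ_p$, and let $\Lambda\subset V\otimes\breve\BQ_p$ be a $\CG$-stable lattice with
\begin{equation}\label{lattice}
p\Lambda\subset g\Lambda\subset\Lambda\quad\text{for all } g\in\breve K\Adm(\{\mu\})\breve K .
\end{equation}
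The quotients $\Lambda/g\Lambda$ have constant dimension, and form a vector bundle on this part of $LG$. Let $\omega$ be its determinant. It is equivariant for the left and right actions of $L^+\CG$, since $h$ induces an isomorphism $\Lambda/g\Lambda\to\Lambda/hgh'\Lambda$. Hence $\varphi^*\omega$ descends to a line bundle on $Sh_K^\pf$, again denoted by $\omega$.

\begin{axiom}[Ampleness of the Hodge bundle]\label{ax ample}
There is a pair $(V,\Lambda)$ satisfying \eqref{lattice} for which $\omega$ is ample on $Sh_K^\pf$.
\end{axiom}

\begin{remark}
The standard integral models of Hodge type satisfy both axioms. Such a model is finite over a moduli space of polarized abelian varieties, and $(\CP,\varphi)$ is the contravariant Dieudonn\'e module of the universal abelian scheme, with its $\CG$-structure. For the models of \cite{KP}, see \cite{HK} and \cite[\S 4]{SYZ}. For arbitrary $p$ and $G$, see \cite[\S 4]{PR} when $K$ is the full stabilizer of a point, and \cite{DHKZ} for any parahoric subgroup. The line bundle $\omega$ is a Frobenius twist of the Hodge line bundle, and is therefore ample.
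\end{remark}

For an integer $N$ and a character $\kappa$ of $\overline K$, we denote by $\omega^N(\kappa)$ the line bundle on $Sh_K^\pf$ whose sections are the sections $s$ of $\varphi^*\omega^N$ with $s(hz)=\kappa(h)\,h\cdot s(z)$.

\section{Existence of Hasse invariants}\label{s:Hasse}

In this section we assume Axioms \ref{ax shtuka} and \ref{ax ample}, and prove the following theorem.

\begin{theorem}\label{thm Hasse}
Suppose that $p>c_\mu h_K$. Then there is a line bundle $\CL=\omega^N(\kappa)$ on $Sh_K$, with $N>0$, which has the following properties.

\smallskip
{\rm a)} For every $w\in{}^K\!\Adm(\{\mu\})$, there is a section of $\CL$ over the closure of $EKOR_{K,w}$ whose non-vanishing locus is $EKOR_{K,w}$.

\smallskip
{\rm b)} The restriction of $\CL$ to any closed subvariety which is proper over $k$ is ample.
\end{theorem}

\begin{corollary}\label{cor affine}
Suppose that $p>c_\mu h_K$. Then every EKOR stratum whose closure is proper over $k$ is affine. In particular, all EKOR strata are affine if $Sh_K$ is proper. \qed
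\end{corollary}

\subsection{The weights of $\omega$}
Let $T_0$ be the maximal reductive quotient of $\CI\otimes k$, and let $I^+$ be the kernel of the map $L^+\CI\to T_0^\pf$, $i\mapsto\bar i$. Then $T_0$ is a torus with character group $X^*(S)$, and $T_0^\pf$ is embedded in $L^+\CI$ by Teichm\"uller lifts. Let $V_\epsilon$ be the weight spaces of $S$ in $V\otimes\breve\BQ_p$. We identify $X^*(S)_\BQ$ with $X_*(S)_\BQ$ by means of the form
\[
(\xi,\xi')=\sum\nolimits_\epsilon\dim V_\epsilon\,\langle\epsilon,\xi\rangle\langle\epsilon,\xi'\rangle .
\]
It is positive definite, and invariant under $W_0$ and $\sigma$. For $v\in\tilde W$, put
\[
\chi_v=\sum\nolimits_\epsilon[\Lambda\cap V_\epsilon:v\Lambda\cap V_\epsilon]\,\epsilon ,
\]
where the bracket is the relative length of two lattices. For $v\in\Adm(\{\mu\})$, this is the weight of $T_0$ on $\det(\Lambda/v\Lambda)$.

\begin{lemma}\label{weights}
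There is a point $x_0\in\CA$, fixed by $W_K$, such that $\chi_v=x_0-vx_0$ for all $v\in\tilde W$.
\end{lemma}

\begin{proof}
We have $\chi_{vv'}=\chi_v+v\chi_{v'}$. For $t\in T(\breve\BQ_p)$, the coefficient of $\epsilon$ in $\chi_t$ is $\val\det(t|V_\epsilon)=-\dim V_\epsilon\langle\epsilon,\xi_t\rangle$. Hence $\chi_t=-\xi_t$. For any $o\in\CA$, the cocycle $v\mapsto\chi_v-(o-vo)$ therefore factors through the finite group $W_0$. So it is of the form $\xi-v\xi$, and we take $x_0=o+\xi$. For $v\in W_K$ we have $v\Lambda=\Lambda$, whence $vx_0=x_0$.
\end{proof}

\subsection{Sections on Demazure varieties}
Let $w\in\Adm(\{\mu\})$, with reduced expression $w=s_1\cdots s_\ell\tau$, where $\ell(\tau)=0$. Let $P_j\supset L^+\CI$ be the minimal parahoric subgroup of $LG$ attached to $s_j$. We put
\[
\tilde Z_w=P_1\times^{L^+\CI}\cdots\times^{L^+\CI}P_\ell\times^{L^+\CI}\tau L^+\CI,\qquad Z_w=\tilde Z_w/L^+\CI .
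\]
Then $Z_w$ is an iterated $\BP^{1,\pf}$-bundle. Its $j$-th boundary divisor is defined by the condition that the $j$-th entry lie in $L^+\CI$. The multiplication map $\tilde Z_w\to LG$ identifies the complement of the boundary with the double coset of $w$, and sends the boundary to double cosets of elements $v<w$. We pull $\omega$ back to $\tilde Z_w$.

An \emph{inversion} of $w$ is an affine root which is positive on $\fa$ and negative on $w\fa$. For $x\in\CA$, we define a vector and a point by
\begin{equation}\label{def y}
\lambda(x)=p\,\sigma^{-1}(x_0)-x_0-(p-1)x,\qquad y_w(x)=(p-1)\sum_{n\ge1}p^{-n}(w\sigma)^nx .
\end{equation}
Note that the coefficients add up to $0$, resp.\ to $1$.

\begin{proposition}\label{section}
Suppose that $\lambda=\lambda(x)$ is rational, and that $\beta(y_w(x))<0$ for all inversions $\beta$ of $w$. Then, for all sufficiently divisible $N>0$, there is a section $s$ of $\omega^N$ on $\tilde Z_w$ whose zero set is the boundary, which is invariant under $I^+\times I^+$, and which satisfies
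\begin{equation}\label{transf}
s(ig\sigma(i)^{-1})=(N\lambda)(\bar i)\; i\cdot s(g),\qquad i\in L^+\CI .
\end{equation}
\end{proposition}

\begin{proof}
Put $y=y_w(x)$ and $\eta=y-wx_0$. Let $\theta$ be the linear part of $w\sigma$. We have $p(w\sigma)^{-1}y-y=(p-1)x$, and hence
\begin{equation}\label{eta}
(1-p\theta^{-1})\eta=y-wx_0-p\big((w\sigma)^{-1}y-\sigma^{-1}x_0\big)=\lambda+\chi_w .
\end{equation}
In particular, $\eta$ is rational. We take $N$ such that $N\eta$ and $N\lambda$ are characters of $T_0$.

We first define $s$ on the double coset. Fix a representative $\dot w$ and a basis $e$ of $\det(\Lambda/w\Lambda)$. The pro-unipotent stabilizer of $\dot wL^+\CI$ in $I^+$ fixes $e$. Hence we may put $s_0(u\dot wi)=u\cdot e$, for $u\in I^+$ and $i\in L^+\CI$. Define $t(g)\in T_0^\pf$ by $g\in I^+t(g)\dot wI^+$. Then
\[
s_0(igi')=\chi_w(\bar i)^{-1}\,i\cdot s_0(g),\qquad t(igi')=\bar i\,t(g)\,w(\bar i') .
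\]
We set $s(g)=(N\eta)(t(g))\,s_0(g)^N$. This section is nowhere zero and invariant under $I^+\times I^+$. The endomorphism $w\sigma$ of $T_0$ acts on cocharacters by $p\theta$. Thus \eqref{transf} follows from \eqref{eta}.

It remains to study $s$ along the boundary. We regard $s$ as a rational section of a $T_0$-equivariant line bundle $\mathcal M$ on $Z_w$. Namely, $\mathcal M$ is the tensor product of $\omega^N$ with the sheaf of functions $f$ on $\tilde Z_w$ such that $f(gi)=(Nw^{-1}\eta)(\bar i)f(g)$. By Lemma \ref{weights}, the weight of $\mathcal M$ at a fixed point over $v\in\tilde W$ is
\[
N(\chi_v-vw^{-1}\eta)=N(x_0-vw^{-1}y) .
\]
Now $Z_w$ is covered by perfect affine spaces in which the boundary divisors are coordinate hyperplanes. In such a chart, $s$ is a monomial with exponents in $\BZ[1/p]$. We have to show that its order along the $j$-th divisor is positive.

Let $C_j\simeq\BP^{1,\pf}$ be the curve in $Z_w$ on which the $j$-th entry varies, while the others are the $\dot s_i$ and $\dot\tau$. It meets the boundary in one point, which lies on the $j$-th divisor only. So the order in question has the sign of $\deg\mathcal M|_{C_j}$. The two fixed points of $C_j$ lie over $w$ and over $s_\beta w$, where $\beta=s_1\cdots s_{j-1}(\alpha_{s_j})$ is an inversion of $w$. The tangent weight at the first point is a positive multiple of the gradient of $\beta$, hence of $\beta^\vee$. The product of the degree and this tangent weight is the difference of the weights of $\mathcal M$ at the first and the second point, which is
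\[
N(s_\beta y-y)=-N\beta(y)\,\beta^\vee .
\]
Since $\beta(y)<0$, the degree is positive.
\end{proof}

\subsection{The basic inequality}
The assumption on $p$ enters through the following lemma.

\begin{lemma}\label{ineq}
Suppose that $p>c_\mu h_K$. Let $w\in{}^K\!\Adm(\{\mu\})$. Then $\beta(y_w(x_\ff))<0$ for every inversion $\beta$ of $w$.
\end{lemma}

\begin{proof}
Put $\beta_n=\beta\circ(w\sigma)^n$, an affine root, and $b_n=\beta_n(x_\ff)$. We must show that $\sum_{n\ge1}p^{-n}b_n<0$.

The difference $b_{n+1}-b_n$ is the value of the gradient of $\beta_n$ on $wx_\ff-x_\ff$. Hence it is a periodic function of $n$, and it is at most $c_\mu$ by Lemma \ref{perm}. Since $w\in{}^K\tilde W$, the inversion $\beta$ does not vanish on $\ff$. Thus $b_0>0\ge b_1$. It follows that $b_{n+1}-b_n$ is negative for infinitely many $n>0$. In particular, there is a smallest $r\ge1$ with $b_r\neq0$.

The root $\beta_1$ is negative on $\fa$. If $\beta_n$ is negative on $\fa$ and $b_n=0$, then $\beta_n$ vanishes on $\ff$. As $w\in{}^K\tilde W$, it is then negative on $w\fa=w\sigma\fa$, which means that $\beta_{n+1}$ is negative on $\fa$. By induction, $\beta_r$ is negative on $\fa$, and so $b_r\le-1/h_K$ by \eqref{gap}. Therefore $b_{r+i}\le-1/h_K+ic_\mu$ for $i\ge0$, with strict inequality for large $i$. We obtain
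\[
\sum_{i\ge0}p^{-i}b_{r+i}<\frac p{p-1}\Big(-\frac1{h_K}+\frac{c_\mu}{p-1}\Big)\le0 . \qedhere
\]
\end{proof}

\subsection{Descent to level $K$}

\begin{proof}[Proof of Theorem \ref{thm Hasse}]
Let $\Omega$ be the set of $W_K$-fixed points $x\in\CA$ such that $\beta(y_w(x))<0$ for all $w\in{}^K\!\Adm(\{\mu\})$ and all inversions $\beta$ of $w$. It is open in $\CA^{W_K}$, and non-empty by Lemma \ref{ineq}. Since $x_0$ and $\sigma^{-1}x_0$ are fixed by $W_K$, the map $x\mapsto\lambda(x)$ is an affine bijection from $\CA^{W_K}$ to $X^*(S)_\BR^{W_K}=X^*(\overline K)_\BR$.

a) Let $\lambda$ be any rational point of $\lambda(\Omega)$. We show that $\omega^N(N\lambda)$ has property a) for all sufficiently divisible $N$. Fix $w$, and consider
\[
\pi\colon Y=L^+\CI\backslash(\CP\times_{LG}\tilde Z_w)\longrightarrow Sh_K^\pf ,
\]
where $L^+\CI$ acts on $\tilde Z_w$ by $\sigma$-conjugation. The map $\pi$ is the composite of a base change of the Demazure map and of the flag bundle $L^+\CI\backslash\CP\to Sh_K^\pf$. Hence it is the perfection of a proper morphism. By \eqref{transf}, the section of Proposition \ref{section} defines a section $s$ of $\pi^*\omega^N(N\lambda)$. By Theorem \ref{pieces} a) and b), the image of $\pi$ contains $EKOR_{K,w}$, and the non-vanishing locus of $s$ is exactly $\pi^{-1}(EKOR_{K,w})$.

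We claim that a power of $s$ is constant on all closed fibers of $\pi$. This is clear outside $EKOR_{K,w}$. Let $z\in\CP(k)$ with $g=\varphi(z)\in G_w$. The fiber over the image of $z$ consists of the cosets $\breve Ih\subset\breve K$ with $hg\sigma(h)^{-1}\in\breve Iw\breve I$, and the values of $s$ on it are the non-zero vectors
\begin{equation}\label{values}
(N\lambda)(h)^{-1}\,h^{-1}\cdot s(hg\sigma(h)^{-1})\in\det(\Lambda/g\Lambda)^N .
\end{equation}
There are only finitely many, since the fiber is proper. As $k=\overline{\mathbb F}_p$, their ratios generate a finite subgroup of $k^\times$. This subgroup does not change when $g$ is $\sigma$-conjugated by $\breve K$. Nor does it change when $g$ is replaced by $k_1gk_2$ with $k_1,k_2\in\breve K_1$. Indeed, $\breve K_1$ is normal in $\breve K$ and contained in $I^+$; so the set of cosets stays the same, and all vectors \eqref{values} are transported by $k_1$. By Theorem \ref{pieces} a), the subgroup is the same for all points of the stratum. This proves the claim.

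Replace $s$ by such a power, and $N$ by the corresponding multiple. The two pullbacks of $s$ to the reduced scheme $Y\times_{\pi(Y)}Y$ then agree. Sections of vector bundles on perfect schemes descend along proper surjections \cite[Theorem 4.1]{BS}. Hence $s$ comes from a section over the closed subset $\pi(Y)$, with non-vanishing locus $EKOR_{K,w}$. We restrict it to the closure of the stratum, and pass to a further power which is defined before perfection. As there are finitely many $w$, this proves a).

b) Choose a rational $\varepsilon>0$ with $(1+\varepsilon)\lambda\in\lambda(\Omega)$. For sufficiently divisible $N$, the line bundle $\CL'=\omega^N(N(1+\varepsilon)\lambda)$ also has property a). Any irreducible complete curve in $Sh_K$ has a dense open subset in some stratum, and hence carries a non-zero section of $\CL'$. Thus $\CL'$ is nef on every complete subvariety. The class of $\CL=\omega^N(N\lambda)$ is a combination of the classes of $\CL'$ and of the ample bundle $\omega$, with positive coefficients. This implies b).
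\end{proof}

\section{Monomial valuations}\label{s:val}

In this section, we prove the inequality on which the examples are based. It is independent of the preceding sections.

Let $X$ be a smooth variety over $k$, not necessarily connected. Let $D_j$, for $j$ in a finite set $J$, be positive rational multiples of smooth divisors which together have simple normal crossings. For $B\subset J$, let $D_B$ be the intersection of the supports of the $D_j$ with $j\in B$. Let $f$ be a regular function on the complement of all the $D_j$.

Let $\nu\in\BR_{\ge0}^J$ have support $B\neq\emptyset$. At the generic point of each component of $D_B$, there is the monomial valuation which gives the value $\nu_j$ to a local equation of $D_j$, for $j\in B$. We denote by $v_f(\nu)\in\BR\cup\{\infty\}$ the minimum of the values of $f$ under these valuations. Clearly $v_f(c\nu)=c\,v_f(\nu)$ for $c>0$.

\begin{lemma}\label{concave}
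Let $\nu$ have support $B\neq\emptyset$. Let $j'_1,j''_1,\dots,j'_r,j''_r$ be distinct elements of $J\smallsetminus B$. Let $c_1,\dots,c_r\in\BQ^J$ be such that, outside $B$, the vector $c_s$ is positive at $j'_s$ and $j''_s$, and zero elsewhere. Assume that every closed point of a dense open subset of $D_B$ lies in the image of a morphism $\gamma\colon(\BP^1)^r\to D_B$ such that

\smallskip
{\rm (i)} the degree of $\gamma^*\CO(D_j)$ on the $s$-th factor is $c_{s,j}$, up to a positive factor independent of $s$ and $j$;

{\rm (ii)} $\gamma^{-1}(D_{j'_s})=\{t_s=0\}$ and $\gamma^{-1}(D_{j''_s})=\{t_s=\infty\}$, as sets.

\smallskip
\noindent Let $\nu',\nu''\in\BR^J_{\ge0}$ be supported in $B\cup\{j'_1,\dots,j'_r\}$, resp.\ in $B\cup\{j''_1,\dots,j''_r\}$, and suppose that
\[
\nu'+\nu''=\nu+\sum\nolimits_s\varepsilon_sc_s,\qquad\varepsilon_s>0 .
\]
Then $v_f(\nu')+v_f(\nu'')\le v_f(\nu)$.
\end{lemma}

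\begin{proof}
By rescaling, we may assume that the $D_j$ are reduced, with local equations $x_j$. We may also assume that $v_f(\nu)$ is finite. Regard $f$ as a section of $\CO(M\sum D_j)$, for large $M$. We filter this sheaf by the $\nu$-weight of the monomials in the $x_j$, $j\in B$. The graded piece of weight $b$ is the direct sum of the line bundles
\[
\CO\Big(-\sum_{j\in B}e_jD_j+M\sum_{j\notin B}D_j\Big)\Big|_{D_B},\qquad e\in\BZ_{\ge-M}^B,\quad\langle\nu,e\rangle=b .
\]
Since these have no torsion, $v_f(\nu)$ is the weight of the last step of the filtration which contains $f$. In particular, at every closed point of $D_B$, all monomials in the Laurent expansion of $f$ have weight at least $v_f(\nu)$. The same applies to $\nu'$ and $\nu''$.

Choose $e$ with $\langle\nu,e\rangle=v_f(\nu)$ such that the corresponding component $g$ of the initial form of $f$ is non-zero. Thus $g$ is a rational section of $\CO(-\sum_{j\in B}e_jD_j)|_{D_B}$, and at each point of $D_B$ it is the coefficient of $x^e$ in $f$. Choose $\gamma$ through a point at which $g\neq0$, and which lies on no $D_j$ with $j\notin B$. After rescaling the $c_s$ and the $\varepsilon_s$, the factor in (i) is $1$. By (i), the image of $\gamma$ misses $D_j$ if $j$ is not in $B$ and is none of the $j'_s,j''_s$.

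Hence $\gamma^*g$ is a non-zero rational section of the line bundle of multidegree $(-\langle c_s,e\rangle)_s$, regular on $\mathbb G_m^r$. In the standard trivialization at $(0,\dots,0)$, it is a Laurent polynomial. Let $\prod t_s^{u_s}$ be one of its monomials. Expand $g$ at $\gamma(0,\dots,0)$ in the variables $x_{j'_s}$, which pull back to unit multiples of $t_s^{c_{s,j'_s}}$. This expansion must contain a monomial $\prod x_{j'_s}^{n_s}$ with $c_{s,j'_s}n_s\le u_s$ for all $s$. Since $\nu'_{j'_s}=\varepsilon_sc_{s,j'_s}$, we obtain
\[
v_f(\nu')\le\sum_{j\in B}\nu'_je_j+\sum_s\varepsilon_su_s .
\]
In the standard trivialization at $(\infty,\dots,\infty)$, the same monomial has the exponents $-\langle c_s,e\rangle-u_s$ in the variables $1/t_s$. So we obtain in the same way
\[
v_f(\nu'')\le\sum_{j\in B}\nu''_je_j-\sum_s\varepsilon_s\big(\langle c_s,e\rangle+u_s\big) .
\]
The sum of the two right-hand sides is $\langle\nu,e\rangle$.
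\end{proof}

\section{Non-affine strata}\label{s:non}

In this section we show that the bound in Corollary \ref{cor affine} is optimal.

\subsection{The set-up}
Let $m\ge2$ and $d\ge2$ be integers, and put $n=4m$. Let $E$ be the composite of an imaginary quadratic field in which $p$ splits and a totally real field of degree $d$ in which $p$ is inert. Choose a central division algebra of degree $n$ over $E$, split above $p$, with an involution of the second kind of signature $(2m,2m)$ at every infinite place. It defines a Shimura datum of PEL type with
\[
G=\mathbb G_m\times\Res_{\BQ_{p^d}/\BQ_p}\GL_n,\qquad c_\mu=1 .
\]
Extend the standard basis $e_0,\dots,e_{n-1}$ to all indices by $e_{j+n}=pe_j$. Let $\Lambda_j$ be the lattice spanned by the $e_i$ with $i\ge j$. Let $I$ be the Iwahori subgroup attached to the chain $(\Lambda_j)_j$, and $K$ the parahoric subgroup attached to $(\Lambda_{4j})_j$. Then $h_K=m$.

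We take the integral models of \cite[ch.~6]{RZ}. As $p$ splits in the quadratic field, the polarization only serves to recover one half of the $p$-divisible group from the other, and $p=2$ is allowed. These models are flat \cite{Go}. They are projective, since they are projective over the model of hyperspecial level, which is projective by \cite[\S5]{Ko}. From now on we omit the factor $\mathbb G_m$.

We view elements of the Iwahori Weyl group of $\GL_n$ as permutations of $\BZ$ which commute with $j\mapsto j+n$, acting by $e_j\mapsto e_{w(j)}$. The simple reflection $s_j$, for $j\in\BZ/n$, interchanges $j-1$ and $j$. Let $\tau(j)=j+2m$. Put
\[
r_0=\prod_{j\text{ even}}s_j,\qquad r_1=\prod_{j\text{ odd}}s_j,\qquad r_*=\prod_{4\mid j}s_j,
\]
and
\begin{equation}\label{word}
w=r_*(r_1r_0)^{m-1}\tau .
\end{equation}
The element $r_1r_0$ adds $2$ to odd integers and subtracts $2$ from even integers. Hence
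\[
w(j)-j=2,\quad n-1,\quad 1,\quad n-2\qquad\text{for } j\equiv0,\ 1,\ 2,\ 3\pmod4 .
\]
Counting inversions gives $\ell(w)=m(4m-3)$, so that \eqref{word} is reduced. As $j\le w(j)\le j+n$, the element $w$ is admissible for $(1^{(2m)},0^{(2m)})$, cf.\ \cite{KR}. The values of $w^{-1}$ on $0,1,2,3$ are $1-n,\,3-n,\,0,\,2$, which increase, and $w$ commutes with $j\mapsto j+4$. Therefore
\[
\mathbf w=(w,\dots,w)\in{}^K\!\Adm(\{\mu\}) .
\]

\begin{theorem}\label{thm nonaffine}
Suppose that $p\le m$. If $d$ is sufficiently large, then neither $EKOR_{K,\mathbf w}$ nor $KR_{I,\mathbf w}$ is affine. In particular, no ample line bundle on $Sh_K$ admits a Hasse invariant for $EKOR_{K,\mathbf w}$.
\end{theorem}

\subsection{Configurations of lattices}\label{ss:conf}
A point of $Sh_I(k)$ gives an isocrystal $\bigoplus_{i\in\BZ/d}H_i$, with Frobenius $F\colon H_{i-1}\to H_i$, and a complete periodic lattice chain $(M_{i,j})_j$ in each $H_i$. It lies in $KR_{I,\mathbf w}$ if, for all $i$, the chains $(M_{i,j})_j$ and $(FM_{i-1,j-2m})_j$ are in relative position $w\tau^{-1}$.

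The special fiber of the local model is a union of Schubert varieties \cite{Go}. We pull back the Demazure resolution of the Schubert variety belonging to $KR_{I,\mathbf w}$ through the local model diagram \cite[ch.~3]{RZ}. This gives a smooth variety $X$ over $Sh_I$ which contains $KR_{I,\mathbf w}$ as the complement of a divisor with simple normal crossings. A point of $X^\pf$ is a point of $Sh_I^\pf$ together with, for each $i$, a gallery of lattice chains of type $r_*(r_1r_0)^{m-1}$ from $(M_{i,j})_j$ to $(FM_{i-1,j-2m})_j$, in which repetitions are allowed. (After applying $pF^{-1}$, these are the galleries in the local model between the Hodge filtration and the closed orbit.) There is one boundary divisor for each step of each gallery; it is the locus where this step is a repetition.

The boundary divisors have a common point. Indeed, the basic locus is non-empty \cite{KMS}. Its isocrystal contains chains with $FM_{i-1,j-2m}=M_{i,j}$, and we may take constant galleries.

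We now index the lattices in the galleries in a more convenient way. Put $\bv=(2m-1,-1)$ and
\[
\Delta=\BZ(2,-2)+\BZ\bv=\{(a,b)\in\BZ^2\mid a+b=l(2m-2)\text{ with }l\in\BZ,\ l\equiv a\bmod2\} .
\]
A \emph{cell} is either a point $A\in\BZ^2$, or a symbol $A^*$ with $A\in\Delta$. For $A=(a,b)$, the \emph{level} of $A$ and of $A^*$ is $a-b$. Write
\[
A'=A+(1,0),\qquad A''=A+(0,1),\qquad A^+=A+(1,1) .
\]
To each $A\notin\Delta$ we attach one \emph{arrow} $A\to A^+$. To each $A\in\Delta$ we attach two arrows $A\to A^*$ and $A^*\to A^+$. In all cases, we call $A'$ and $A''$ the \emph{sides} of the arrow; its source and target are its \emph{ends}. Every cell is the source of one arrow and the target of one arrow. The group $\Delta$ acts by translation on cells and on arrows. Let $\Gamma\subset\Delta$ be the subgroup generated by $(2m,-2m)$ and $d\bv$. It has finitely many orbits.

Let $C$ be the set of cells
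\[
(2i,-2i)^*,\quad(2i+1,-2i),\quad(2i+2,-2i),\quad(2i+2,-2i-1)\qquad(i\in\BZ) .
\]
It has one cell on each level. Let a letter $s_j$ replace each cell of level $\equiv j\bmod n$ by the target of its arrow. Then the word $r_*(r_1r_0)^{m-1}$, read from the left, transforms $C$ into $C+\bv$. Indeed, after $r_*$ we have the points with $a+b\in\{1,2\}$. After $(r_1r_0)^{m-2}r_1$ we have those with $a+b\in\{2m-2,2m-1\}$, and the last factor $r_0$ gives $C+\bv$.

For each $i\in\BZ$, we transport the gallery in $H_{-i}$ to $H_0$ by $F^i$, and attach its lattices to the cells between $C+i\bv$ and $C+(i+1)\bv$. We obtain a lattice $M(A)\subset H_0$ for each cell $A$, such that

\smallskip
(1) for each arrow with sides $A',A''$, the lattices at both ends contain $M(A')$, and are contained in $M(A'')$, with colength one;

(2) $M(A+(2m,-2m))=pM(A)$ and $M(A+d\bv)=F^dM(A)$.

\smallskip
\noindent Conversely, consider a family of such configurations in a fixed $H_0$, over a perfect scheme. Its restrictions to the sets $C+i\bv$ give chains whose relative position with their Frobenius translates is $\le\mathbf w$, hence admissible. So it defines a morphism to the perfection of the Rapoport-Zink space \cite[Proposition 3.11]{Zh}, hence by uniformization \cite[ch.~6]{RZ} to $Sh_I$, and finally to $X$.

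For an arrow $e$ with sides $A',A''$, let $D_e$ be the divisor on $X^\pf$ of the map of line bundles
\begin{equation}\label{De}
M(\text{source of }e)/M(A')\longrightarrow M(A'')/M(\text{target of }e) .
\end{equation}
It is a positive rational multiple of a boundary divisor of $X$. We choose a set $J$ of representatives for the arrows modulo $\Gamma$. Then $X$ and $(D_e)_{e\in J}$ are as in section \ref{s:val}. For a function $\psi$ on cells, we put
\[
\partial\psi(e)=\psi(A')+\psi(A'')-\psi(\text{source of }e)-\psi(\text{target of }e) .
\]
We call $\psi$ \emph{periodic} if $\psi(A+(2m,-2m))=\psi(A)$ and $\psi(A+d\bv)=p^d\psi(A)$. In this case $\partial\psi$ is determined by its restriction to $J$, and we view it as an element of $\BR^J$.

\subsection{A family of periodic functions}
The next proposition is the combinatorial part of the proof. By a \emph{break point} of a piecewise linear function we mean a point where its slope changes.

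\begin{proposition}\label{family}
Suppose that $p\le m$ and that $d$ is sufficiently large. Then there are real numbers $0<u_1<1<u_2$ and periodic functions $\psi_t$, for $t>0$, with the following properties. Put $R=u_2/u_1$.

\smallskip
{\rm a)} For each cell $A$, the function $t\mapsto\psi_t(A)$ is concave and piecewise linear, and its break points form one coset of $R^\BZ$. We call them the break points of $A$. Furthermore, $\psi_{Rt}=u_2\psi_t$.

\smallskip
{\rm b)} For each arrow $e$, the break points of its source and of its target are distinct and alternate. The function $t\mapsto\partial\psi_t(e)$ vanishes on each closed interval from a break point of the source to the next break point of the target. It is positive on the complement of these intervals, and this complement contains all break points of the sides of $e$.
\end{proposition}

\begin{proof}
\emph{Step 1.} Let $\rho>0$, $\rho\neq1$. For $(a,b)\in\BZ^2$, let $l(a,b)$ be the largest integer $l\equiv a\bmod2$ with $l(2m-2)<a+b$. We define $\delta=\delta_\rho$ on $\BZ^2$ by
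\begin{gather*}
\delta(0,0)=1+\rho^{-2}+(m-2)(1+\rho^{-1}),\\
\delta(a+1,b)-\delta(a,b)=(\rho-1)\rho^{l(a,b)},\qquad\delta(a,b+1)-\delta(a,b)=(\rho-1)\rho^{l(b,a)} .
\end{gather*}
This is consistent. Indeed, if $(a,b)\notin\Delta$, then $l(a,b+1)=l(a,b)$ and $l(b,a+1)=l(b,a)$. If $(a,b)\in\Delta$, then $l(a,b)=l(b,a)$, and both exponents increase by $2$. We also see that
\begin{equation}\label{wave}
\delta(A')+\delta(A'')=\delta(A)+\delta(A^+)\qquad\text{for }A\notin\Delta .
\end{equation}
The increments are invariant under $(2,-2)$, and $\delta(1,-1)=\delta(-1,1)$ by symmetry. Hence $\delta$ is invariant under $(2,-2)$. Translation by $\bv$ multiplies the increments by $\rho$. Summing along the path $(0,0),(1,0),(1,1),(2,1),\dots,(2m-3,1)$, we find
\[
\delta(\bv)=\delta(2m-3,1)=\delta(0,0)+(\rho-1)\big(\rho^{-2}+1+(m-2)(1+\rho^{-1})\big)=\rho\,\delta(0,0) .
\]
Thus $\delta(A+\bv)=\rho\,\delta(A)$ for all $A$. The function $\delta$ is strictly increasing in both variables if $\rho>1$, and strictly decreasing if $\rho<1$. Being positive on $\Delta$, it is positive everywhere. Finally, for $A=(0,0)$ we have
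\begin{equation}\label{PQ}
\begin{aligned}
\delta(A')+\delta(A'')-\delta(A^+)&=P(\rho):=\rho^{-1}(m-1+m\rho-\rho^2),\\
\delta(A')+\delta(A'')-\delta(A)&=Q(\rho):=m-1+m\rho^{-1}-\rho^{-2} .
\end{aligned}
\end{equation}

\smallskip
\emph{Step 2.} Let $\rho_0$ be the positive root of $\rho^2-m\rho-(m-1)$. Then
\[
\rho_0>m\ge p .
\]
Both $P$ and $Q$ are positive on $[\rho_0^{-1},\rho_0]$, except that $P(\rho_0)=0$ and $Q(\rho_0^{-1})=0$. Consider the equation
\begin{equation}\label{ivt}
(\rho/p)^d\,P(\rho)/Q(\rho)=1 .
\end{equation}
As $d\to\infty$, the left-hand side tends to $\infty$ at each $\rho\in(p,\rho_0)$, and to $0$ at each $\rho\in(\rho_0^{-1},1)$. For fixed $d$, it vanishes at $\rho_0$ and tends to $\infty$ at $\rho_0^{-1}$. Hence for large $d$ there are solutions $\rho_1\in(p,\rho_0)$ and $\rho_2\in(\rho_0^{-1},1)$ of \eqref{ivt}, with $\rho_1\to\rho_0$ and $\rho_2\to\rho_0^{-1}$ as $d\to\infty$. For $i=1,2$, we put $\delta_i=\delta_{\rho_i}$ and
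\[
u_i=P(\rho_i)/Q(\rho_i)=(p/\rho_i)^d .
\]
Then $u_1<1<u_2$. Using \eqref{PQ}, we extend $\delta_i$ to a positive function on all cells by
\begin{equation}\label{star}
\delta_i(A^*)=\delta_i(A')+\delta_i(A'')-\delta_i(A^+)=u_i\big(\delta_i(A')+\delta_i(A'')-\delta_i(A)\big),\qquad A\in\Delta .
\end{equation}

Put $\vartheta=\delta_2/\delta_1$. On $\BZ^2$ this function is strictly decreasing in both variables, and $\vartheta(A+d\bv)=R^{-1}\vartheta(A)$. Modulo $(2,-2)$, the vector $d\bv$ is congruent to some $(a,b)$ with $a\ge2$ and $b\ge1$. Hence
\begin{equation}\label{order1}
\vartheta(A^+)<\vartheta(A'),\,\vartheta(A'')<\vartheta(A)<R\,\vartheta(A^+)\qquad\text{for }A\in\BZ^2 .
\end{equation}
For large $d$ we also have
\begin{equation}\label{order2}
\vartheta(A)<\vartheta(A^*)<R\,\vartheta(A^+)\qquad\text{for }A\in\Delta .
\end{equation}
It suffices to check this for $A=(0,0)$. As $d\to\infty$, the numbers $\vartheta(A)$ and $\vartheta(A^+)$ have finite positive limits, whereas $\vartheta(A^*)=P(\rho_2)/P(\rho_1)\to\infty$ and $R^{-1}\vartheta(A^*)=Q(\rho_2)/Q(\rho_1)\to0$.

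\smallskip
\emph{Step 3.} For each cell $A$, we define
\begin{equation}\label{def psi}
\psi_t(A)=\min_{q\in\BZ}\big(u_1^q\,\delta_1(A)\,t+u_2^q\,\delta_2(A)\big) .
\end{equation}
As $\rho_i^d=p^du_i^{-1}$, a shift of $q$ shows that $\psi_t$ is periodic. In the same way, $\psi_{Rt}=u_2\psi_t$. Put $\zeta=(u_2-1)/(1-u_1)$. The minimum is attained at $q$ precisely for
\[
\zeta R^{q-1}\vartheta(A)\le t\le\zeta R^q\vartheta(A) .
\]
This proves a).

Now let $e$ be an arrow with source $A_0$, target $A_1$ and sides $A',A''$. If $A_1=A^*$, we replace $\delta_i(A^*)$ by $u_i^{-1}\delta_i(A^*)$ for the discussion of this arrow. This does not change \eqref{def psi}, and divides $\vartheta(A^*)$ by $R$. By \eqref{wave} and \eqref{star}--\eqref{order2}, we then have in all cases
\[
\partial\delta_1(e)=\partial\delta_2(e)=0,\qquad\vartheta(A_1)<\vartheta(A'),\,\vartheta(A'')<\vartheta(A_0)<R\,\vartheta(A_1) .
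\]
On $[\zeta R^{q-1}\vartheta(A_0),\zeta R^q\vartheta(A_1)]$, the minimum in \eqref{def psi} is attained at $q$ for all four cells. Hence $\partial\psi_t(e)=0$ there. On $[\zeta R^q\vartheta(A_1),\zeta R^q\vartheta(A_0)]$, the functions $\psi_t(A_0)$ and $\psi_t(A_1)$ are affine in $t$, while each side has a break point in the interior. On this interval $\partial\psi_t(e)$ is therefore concave, not affine, and zero at both ends. So it is positive in the interior. This proves b).
\end{proof}

\subsection{Rational curves in the boundary}
We keep the assumptions of Proposition \ref{family}. The break points of all cells form a discrete subset of $(0,\infty)$, stable under multiplication by $R^{\pm1}$. We enumerate it as $\cdots<t_{i-1}<t_i<t_{i+1}<\cdots$, and put
\[
\nu_i=\partial\psi_{t_i}\in\BR^J_{\ge0} .
\]
Each $\nu_i$ is non-zero. Indeed, let $e$ be an arrow whose target breaks at $t_{i-1}$. Then $\partial\psi_t(e)$ is positive from $t_{i-1}$ until after the next break point of the sides of $e$, and in particular at $t_i$.

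\begin{proposition}\label{three}
Let $f$ be a regular function on $KR_{I,\mathbf w}$. Write $t_i=\alpha t_{i-1}+\beta t_{i+1}$, with $\alpha+\beta=1$. Then
\[
\alpha\,v_f(\nu_{i-1})+\beta\,v_f(\nu_{i+1})\le v_f(\nu_i) .
\]
\end{proposition}

\begin{proof}
We will apply Lemma \ref{concave}. Let $B$ be the support of $\nu_i$. Call a cell \emph{mobile} if $t_i$ is one of its break points, and let $A_1,\dots,A_r$ represent the mobile cells modulo $\Gamma$. Let $j'_s\in J$, resp.\ $j''_s\in J$, represent the arrow with source $A_s$, resp.\ with target $A_s$. Proposition \ref{family} b) gives the following facts.

\begin{itemize}
\item The $j'_s,j''_s$ are distinct and do not lie in $B$.
\item Every arrow with a mobile side lies in $B$ modulo $\Gamma$. If one end of an arrow is mobile, then its other end and its sides are not.
\item The support of $\nu_{i-1}$ lies in $B\cup\{j'_1,\dots,j'_r\}$, and the support of $\nu_{i+1}$ lies in $B\cup\{j''_1,\dots,j''_r\}$.
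\end{itemize}

Let $\chi_s$ be the periodic function supported on $A_s+\Gamma$ with $\chi_s(A_s)=1$, and put $c_s=-\partial\chi_s$. Outside $B$, the vector $c_s$ is positive at $j'_s,j''_s$ and zero elsewhere. By Proposition \ref{family} a), we have $\alpha\psi_{t_{i-1}}+\beta\psi_{t_{i+1}}=\psi_{t_i}-\sum\varepsilon_s\chi_s$ with $\varepsilon_s>0$. Hence
\[
\alpha\nu_{i-1}+\beta\nu_{i+1}=\nu_i+\sum\nolimits_s\varepsilon_sc_s .
\]

It remains to construct the morphisms $\gamma$. Let $z\in D_B(k)$, with configuration $M$, and let $A$ be mobile. We claim that condition (1) of \S\ref{ss:conf} only requires $M(A)$ to lie between two lattices $M_-\subset M_+$ attached to non-mobile cells, with $M_+/M_-$ of length two. This is clear if $A\notin\BZ^2$. If $A\in\BZ^2$, then the cells related to $A$ by (1) are the ends of the arrows attached to $A-(1,0)$ and to $A-(0,1)$. These arrows have $A$ as a side, so they lie in $B$. As $z\in D_B$, the lattices at their ends all equal one lattice $M_+$ for $A-(1,0)$, and one lattice $M_-$ for $A-(0,1)$. This proves the claim. By (1) and (2), and since $n>2$, the quotient $M_+/M_-$ is killed by $p$.

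We may therefore let each $M(A_s)$ run independently through a projective line, define the lattices at the other mobile cells by (2), and keep all remaining lattices fixed. By \S\ref{ss:conf}, we obtain a morphism $(\BP^{1,\pf})^r\to X$ through $z$. It lands in $D_B$, since no arrow in $B$ has a mobile end. After a Frobenius twist, it comes from a morphism $\gamma\colon(\BP^1)^r\to D_B$.

On the $s$-th factor, $M(A_s)/M_-$ is the tautological bundle, of degree $-1$, and applying $F^d$ multiplies degrees by $p^d$. Thus the determinant of $M(A)$, relative to a constant lattice, has degree $-\chi_s(A)$ for every cell $A$. By \eqref{De}, the degree of $D_e$ on this factor is $-\partial\chi_s(e)$. This is condition (i).

The preimage of $D_{j'_s}$, resp.\ $D_{j''_s}$, is the locus where $M(A_s)$ equals the lattice at the other end of the corresponding arrow. Condition (ii) holds, for a suitable choice of coordinates, as soon as these two fixed lattices are different. This is an open condition on $z$. Suppose that it fails on a whole component $Z$ of $D_B$. Then $Z\cap D_{j'_s}=Z\cap D_{j''_s}$, and this set is non-empty since $Z$ contains the image of $\gamma$ for $z\in Z$. This contradicts the fact that the boundary has simple normal crossings. Hence (ii) holds on a dense open subset of $D_B$, and Lemma \ref{concave} applies.
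\end{proof}

\begin{proof}[Proof of Theorem \ref{thm nonaffine}]
We claim that $v_f(\nu_0)\ge0$ for every regular function $f$ on $KR_{I,\mathbf w}$. We may assume that $v=v_f(\nu_0)$ is finite. By Proposition \ref{three}, all $v_f(\nu_i)$ are then finite, and $t_i\mapsto v_f(\nu_i)$ extends to a concave function of $t$. By Proposition \ref{family} a), its values at $R^{-1}t_0$, $t_0$, $Rt_0$ are $u_2^{-1}v$, $v$, $u_2v$. Concavity gives
\[
v\ \ge\ \frac{R\,u_2^{-1}+u_2}{R+1}\,v\ =\ \frac{u_1^{-1}+u_2}{u_1^{-1}u_2+1}\,v .
\]
The last fraction is smaller than $1$, because $(u_1^{-1}-1)(u_2-1)>0$. Hence $v\ge0$, as claimed.

Let $B$ be the support of $\nu_0$. Then $D_B$ is non-empty, since the boundary divisors have a common point. Let $\mathcal V$ be the ring of the monomial valuation attached to $\nu_0$ and to a component of $D_B$. We obtain morphisms
\[
\operatorname{Spec}\mathcal V\longrightarrow X\longrightarrow Sh_I\longrightarrow Sh_K .
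\]
The generic point maps to $KR_{I,\mathbf w}$, and from there to $EKOR_{K,\mathbf w}$. The closed point maps to some $KR_{I,\mathbf w'}$ with $\mathbf w'<\mathbf w$. By Theorem \ref{pieces} b), its image in $Sh_K$ does not lie in $EKOR_{K,\mathbf w}$.

By the claim, every regular function on $EKOR_{K,\mathbf w}$ pulls back to an element of $\mathcal V$. If this stratum were affine, we would obtain a morphism $\operatorname{Spec}\mathcal V\to EKOR_{K,\mathbf w}$ which agrees with the one above at the generic point. This is impossible, since $Sh_K$ is separated. The same argument applies to $KR_{I,\mathbf w}\subset Sh_I$. The last assertion follows since $Sh_K$ is projective.
\end{proof}

Together with Corollary \ref{cor affine}, this gives the following statement.

\begin{corollary}
Let $p$ be a prime and let $m\ge1$. Consider the Shimura varieties of Hodge type with proper special fiber for which $G$ splits over $\breve\BQ_p$ and $h_K=m$. The EKOR strata of all of them are affine if and only if $p>m$. \qed
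\end{corollary}

\section{The Siegel case}\label{s:Siegel}

Let $G=\mathrm{GSp}_{2g}$, and let $(\Lambda_j)_{j\in\BZ}$ be the standard self-dual lattice chain. Let $\mathcal J\subset\BZ/2g$ be a non-empty subset with $\mathcal J=-\mathcal J$, and let $K$ be the stabilizer of the $\Lambda_j$ with $j\bmod 2g\in\mathcal J$. Then $Sh_K$ parametrizes polarized chains of abelian varieties $(A_j)_{j\in\mathcal J}$. We have $c_\mu=1$. The coefficients $m_i$ are $1,2,\dots,2,1$, so that $h_K=|\mathcal J|$.

In this case no twist by a character is needed. Take for $\Lambda$ the direct sum of the $\Lambda_j$, $j\in\mathcal J$. Then $\omega$ is, up to a Frobenius twist, the tensor product of the Hodge line bundles of the $A_j$. For a single lattice $\Lambda_j$, the point of Lemma \ref{weights} is fixed by the Weyl group of the stabilizer of $\Lambda_j$. Modulo the center, it is therefore the corresponding vertex of $\fa$. For the direct sum, we may take for $x_0$ the average of these points. The $i$-th vertex, if it occurs, occurs $m_i$ times, and $\alpha_i$ takes the value $1/m_i$ on it. Hence we may take $x_\ff=x_0$. Since $\sigma$ acts trivially on $\CA$, we have $\lambda(x_\ff)=0$. Lemma \ref{ineq} and the proof of Theorem \ref{thm Hasse} now give the first part of the following result.

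\begin{corollary}
Suppose that $p>|\mathcal J|$. Then every EKOR stratum of $Sh_K$ has a Hasse invariant which is a section of a positive power of $\bigotimes_{j\in\mathcal J}\det\omega_{A_j}$. Every EKOR stratum of $p$-rank zero is affine.
\end{corollary}

\begin{proof}
The second part follows from the first, since the locus of $p$-rank zero is closed in $Sh_K$ and proper over $k$, cf.\ \cite[\S2]{GY}.
\end{proof}

For paramodular level and for Siegel parahoric level, this covers all odd primes and all $g$. For Iwahori level, the condition is $p>2g$.

\end{document}
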